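# The outer automorphism group of the Toeplitz algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal T$ be the C\*-algebra generated by all Toeplitz operators with bounded symbols on the Hardy space. We prove that its outer automorphism group is the group of strongly quasisymmetric homeomorphisms of the circle. We also determine all automorphisms of the form $T_f\mapsto T_{f\circ\sigma}+\text{compact}$, removing the bi-Lipschitz hypothesis from a theorem of Muhly and Xia.

## 1. Introduction

Let $P:L^2(\mathbb T)\to H^2$ be the orthogonal projection, $M_f$ multiplication by $f$, and $T_f=PM_f|_{H^2}$. The Toeplitz algebra is $\mathcal T=C^*(T_f:f\in L^\infty)$. The map $T_f\mapsto f$ extends to a homomorphism $\mathcal T\to L^\infty$, the symbol map, whose kernel is the commutator ideal [Do]. Every \*-automorphism $\alpha$ of $\mathcal T$ therefore induces an automorphism $\hat\alpha$ of $L^\infty$. The automorphism problem for $\mathcal T$ asks which $\hat\alpha$ occur, and how far $\hat\alpha$ determines $\alpha$.

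**Previous results.** Muhly and Xia [MX1, MX2] gave conditions under which a circle homeomorphism $\sigma$ induces an automorphism of $\mathcal T$. In [MX3] they determined the automorphisms satisfying
$$\alpha(T_f)-T_{f\circ\sigma}\ \text{ is compact for all } f\in L^\infty, \tag{1}$$
assuming that $\sigma$ is bi-Lipschitz. The condition amounts to vanishing mean oscillation of $\sigma'$. To my knowledge this is the best previous result. It does not cover automorphisms that fail (1), or maps that are not bi-Lipschitz.

One obstacle is that elements of $\mathcal T$ are hard to recognize. Even the membership of the Cesàro operator was settled only in 2026 [Sa, BS].

**New results.** Let $\mathrm{SQS}$ be the group of *strongly quasisymmetric* homeomorphisms of $\mathbb T$. These are the orientation-preserving, absolutely continuous homeomorphisms for which $|\sigma'|$ is a Muckenhoupt $A_\infty$ weight.

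**Theorem A.**

1. For every $\alpha\in\operatorname{Aut}\mathcal T$ there is $\sigma\in \mathrm{SQS}$ with $\hat\alpha(f)=f\circ\sigma$.
2. Every $\sigma\in\mathrm{SQS}$ occurs in this way.
3. $\hat\alpha$ is the identity if and only if $\alpha=\operatorname{Ad}V$ for a unitary $V\in\mathcal T$.

Thus $\alpha\mapsto\sigma^{-1}$ induces an isomorphism $\operatorname{Out}(\mathcal T)\cong\mathrm{SQS}$.

**Theorem B.** Let $\sigma$ be a homeomorphism of $\mathbb T$ such that $\sigma$ and $\sigma^{-1}$ preserve null sets. An automorphism satisfying (1) exists if and only if $\sigma$ preserves orientation and $\log|\sigma'|\in \mathrm{VMO}$.

For example, every orientation-preserving bi-Lipschitz map lifts to $\mathcal T$. If it has a corner, no lift satisfies (1).

**Method.** The starting point is an idea of Fang, Guo and Wang [FGW]. They twist the Bergman projection by a quasiconformal map and control how the map distorts Carleson boxes. They then dominate the twisted operator by dyadic operators $\sum_Q |Q|^{-1}1_Q\otimes1_Q$ on two shifted grids.

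We use this scheme on the boundary, with norm approximation in place of domination. Section 3 shows that operators of this sparse type lie in $C^*(P,L^\infty)$, and that their closed span is invariant under $\mathrm{SQS}$. Section 4 expresses the derivative of the twisted projection through them, which gives A(2). Sections 5, 6 and 7 prove A(1), A(3) and Theorem B.

## 2. Notation and quoted results

Write $\langle f\rangle_I$ for the average of $f$ over $I$, and $\|f\|_*=\sup_I\langle|f-\langle f\rangle_I|\rangle_I$. Let $\mathcal M$ be the uncentered maximal operator, $CI$ the concentric dilate of $I$, and $\mathcal K$ the compact operators. Put
$$(u\otimes v)f=\langle f,v\rangle u,\qquad (f,g)=\int fg,\qquad u_I=|I|^{-1/2}1_I .$$
The transpose $T^t$ refers to the bilinear pairing $(\cdot,\cdot)$. If $I$ has left endpoint $a$, put $\phi_I(x)=|I|^{-1/2}\phi((x-a)/|I|)$. Finally, $U_\sigma f=|\sigma'|^{1/2}f\circ\sigma$.

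Let $\mathcal A=C^*(P,M_f:f\in L^\infty)$, acting on $L^2$, and let $\mathcal J$ be its closed ideal generated by the commutators $[P,M_f]$. Then $\mathcal K\subset\mathcal A$ and $P\mathcal AP=\mathcal T$. The symbol map vanishes on $P\mathcal JP$, which is densely spanned by differences of Toeplitz products with equal symbols.

We use standard facts about $H^p$, BMO, Carleson measures and $A_\infty$ freely [G, CF]. Recall that $w\in A_\infty$ means that for each $\varepsilon>0$ there is $\delta>0$ such that $w(E)\le\varepsilon w(I)$ whenever $E\subset I$ and $|E|\le\delta|I|$. This is quantitatively equivalent to a reverse Hölder inequality, and to $\langle w\rangle_I\le C\exp\langle\log w\rangle_I$. We also use the following results.

* **Jones [J].** An increasing homeomorphism of $\mathbb R$ acts as an isomorphism of BMO by composition if and only if it is locally absolutely continuous with derivative in $A_\infty$. Call this group $\mathrm{SQS}(\mathbb R)$.
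* **Coifman–Rochberg [CR].** For $x\in I$, $\langle(\mathcal Mf)^{1/2}\rangle_I\le C\,\mathcal Mf(x)^{1/2}$. In particular $\|\log \mathcal M1_E\|_*\le C$ if $|E|>0$.
* **David [Da].** If $z:\mathbb R\to\mathbb C$ satisfies $\frac12|s-t|\le|z(s)-z(t)|\le|s-t|$, then the principal value operator with kernel $(z(s)-z(t))^{-1}$ is bounded on $L^2$ by an absolute constant.
* **Paving [MSS].** For $G\in B(\ell^2)$ and $\varepsilon>0$ there are finitely many diagonal projections $p_j$ with sum $1$ such that $\|\sum_j p_jGp_j-\operatorname{diag}G\|<\varepsilon$.
* **Davidson [Dv].** The operators commuting with $\mathcal T$ modulo $\mathcal K$ are the compact perturbations of $T_f$ with $f\in QC=\mathrm{VMO}\cap L^\infty$.
* **Hartman's theorem.** $(1-P)M_fP$ is compact if and only if $f\in H^\infty+C$. Hence $[P,M_f]$ is compact for $f\in QC$.

Let $c(x)=(x-i)/(x+i)$. The unitary $f\mapsto \pi^{-1/2}(x+i)^{-1}f\circ c$ identifies $\mathcal A,\mathcal J,\mathcal T$ with the corresponding algebras on $\mathbb R$. There
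$$P=\tfrac12(1+iH),\qquad Hf(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(y)}{x-y}\,dy .$$
Composition with $c$ identifies the two BMO spaces [G, Ch. VI]. By Jones's theorem, elements of $\mathrm{SQS}$ fixing $1$ become elements of $\mathrm{SQS}(\mathbb R)$.

## 3. Sparse operators

In this section and the next we work on $\mathbb R$, ignoring endpoints of intervals. A sequence of intervals $(I_n)$, with repetitions allowed, is *$\Lambda$-Carleson* if $\sum_{I_n\subset K}|I_n|\le\Lambda|K|$ for every interval $K$. Enlarging each $I_n$ by a bounded factor gives another Carleson sequence. Decomposing level sets into intervals gives, for lower semicontinuous $h\geq0$,
$$\sum_n|I_n|\inf_{I_n}h\le\Lambda\int h. \tag{2}$$

A sequence $u=(u_n)$ in $L^2$ is *Bessel* if $V_u:e_n\mapsto u_n$ is bounded from $\ell^2$ to $L^2$. Its Bessel norm is $\|V_u\|$.

For $2<p\le\infty$, a *$p$-block* on $I$ is a function $a$ supported in $I$ with $\|a\|_p\le|I|^{1/p-1/2}$. It satisfies
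$$|\langle f,a\rangle|^2\le |I|\inf_I(\mathcal M|f|^{p'})^{2/p'} .$$
By (2), $p$-blocks on a $\Lambda$-Carleson sequence have Bessel norm at most $C_p\sqrt\Lambda$. In the same way, $(\phi_{I_n})$ has Bessel norm at most $C\sqrt\Lambda$ if $|\phi|\le(1+x^2)^{-1}$.

**Definition.** $\mathcal S$ is the norm-closed linear span of the operators $\sum_n a_n\otimes b_n$, where $(I_n)$ is Carleson and $a_n,b_n$ are $p$-blocks on $I_n$ for some $p>2$ independent of $n$.

**Lemma 1.** If $\sigma\in\mathrm{SQS}(\mathbb R)$, then $U_\sigma\mathcal SU_\sigma^*\subset\mathcal S$.

*Proof.* First, $\infty$-blocks suffice to generate $\mathcal S$. Indeed, if $a$ is a $p$-block on $I$ and $2<q<p<\infty$, its part on $\{|a|>t|I|^{-1/2}\}$ is $t^{1-p/q}$ times a $q$-block.

If $a$ is an $\infty$-block on $I$ and $I'=\sigma^{-1}I$, then $|U_\sigma a|^2\le 1_{I'}\sigma'/\int_{I'}\sigma'$. By the reverse Hölder inequality, $U_\sigma a$ is a bounded multiple of a $p$-block on $I'$, with $p>2$ depending only on $\sigma$.

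Finally, let $w=(\sigma^{-1})'\in A_\infty$. By (2) and the reverse Hölder inequality,
$$\sum_{I_n\subset K}w(I_n)\le\Lambda\int_K\mathcal M(w1_K)\lesssim w(K).$$
So $(\sigma^{-1}I_n)$ is Carleson. ∎

Let $\mathcal B$ be $\mathcal A$ or $\mathcal J$. Call Bessel sequences $u,v$ *linked in $\mathcal B$*, written $u\sim v$, if $\sum c_nu_n\otimes v_n\in\mathcal B$ for every $(c_n)\in\ell^\infty$. This relation is symmetric. For fixed $v$, it is preserved by linear combinations and Bessel-norm limits in $u$.

**Lemma 2.** If $u\sim v$, $v'\sim w$ and $\inf_n|\langle v'_n,v_n\rangle|>0$, then $u\sim w$.

*Proof.* Let $G=V_v^*V_{v'}$, and let $D$ be a bounded diagonal operator. For finitely many diagonal projections $p_j$,
$$V_uD\Big(\sum_jp_jGp_j\Big)V_w^*=\sum_j(V_uDp_jV_v^*)(V_{v'}p_jV_w^*)\in\mathcal B .$$
Paving gives $V_uD(\operatorname{diag}G)V_w^*\in\mathcal B$. By hypothesis $\operatorname{diag}G$ is invertible. ∎

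**Proposition 3.** $\mathcal S\subset\mathcal J$.

*Proof.* Fix a Carleson sequence $(I_n)$ with left endpoints $x_n$. For functions $\phi,\psi$, write $\phi\sim\psi$ if $(\phi_{I_n})$ and $(\psi_{I_n})$ are linked in $\mathcal J$.

*Step 1: Cauchy kernels.* Let $r_z(x)=(x-z)^{-1}$. For $\operatorname{Im}z>0$ put $z_n=x_n+|I_n|z$ and $k_n=(r_{\bar z})_{I_n}\in H^2$. Then
$$\langle f,k_n\rangle=2\pi i|I_n|^{1/2}f(z_n)\qquad(f\in H^2).$$
Since $\sum|I_n|\delta_{z_n}$ is a Carleson measure, $(k_n)$ is Bessel. For $\Gamma=\sum c_n\bar k_n\otimes k_n$ and $f,g\in H^2$,
$$\langle\Gamma f,\bar g\rangle=-4\pi^2\sum c_n|I_n|(fg)(z_n).$$
By Carleson's embedding theorem, the right side is a bounded functional of $fg\in H^1$. It therefore equals $\int\psi fg$ for some $\psi\in L^\infty$. Hence $\Gamma=(1-P)M_\psi P\in\mathcal J$, that is, $r_z\sim r_{\bar z}$.

We have $\langle r_z,r_w\rangle\ne0$ whenever $z,w$ lie in the same half-plane. Lemma 2 now gives $r_z\sim r_w$ for such pairs. A second application gives it for all nonreal $z,w$.

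*Step 2: indicators.* The functions $r_z$ with $z\notin\mathbb R\cup\{\pm i\}$ span a dense subspace of $C_0(\mathbb R)$, by uniqueness for Cauchy transforms of measures. Given $\phi\in C_c(\mathbb R)$, approximate $(1+x^2)\phi$ from this span and divide by $1+x^2$. By partial fractions, $\phi$ is approximated by combinations of the $r_z$ with error at most $\varepsilon/(1+x^2)$.

Thus any two functions in $C_c$ are linked. Approximating $1_{[0,1]}$ in $L^4$ by continuous functions supported in $[0,1]$ gives $(u_{I_n})\sim(u_{I_n})$.

*Step 3: blocks.* Let $a_n,b_n$ be $\infty$-blocks on $I_n$. Every interval lies in an interval of comparable length from one of two shifted dyadic grids. After enlarging the intervals and splitting the sum into finitely many parts, we may assume that the $I_n$ are distinct members of one grid. Let the integer $\Lambda$ be a Carleson constant for them.

Call the smallest member strictly containing $I_n$, if there is one, its parent. This makes the family a forest. We can therefore assign integer generations that increase by one from parent to child. The descendants $2\Lambda$ generations below $I_n$ cover at most half of $I_n$. Hence those $N=2\Lambda k$ generations below cover a set $B_n$ with $|B_n|\le2^{-k}|I_n|$.

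Split the family into $N$ classes by generation modulo $N$. Within a class $\mathcal F$, the sets $I_n\setminus B_n$ are disjoint. So there are functions $a,b$ bounded by $1$ such that $au_{I_n}=a_n$ and $bu_{I_n}=b_n$ off $B_n$, for all $n\in\mathcal F$. The differences $au_{I_n}-a_n$ and $bu_{I_n}-b_n$ are $2^{1-k/4}$ times $4$-blocks. Consequently
$$\Big\|\sum_{\mathcal F}a_n\otimes b_n-M_a\Big(\sum_{\mathcal F}u_{I_n}\otimes u_{I_n}\Big)M_b^*\Big\|\lesssim_\Lambda2^{-k/4}.$$
By Step 2, $\operatorname{dist}(\sum a_n\otimes b_n,\mathcal J)\lesssim_\Lambda k2^{-k/4}$. Let $k\to\infty$. ∎

Let $h_I$ be the normalized Haar functions of the standard dyadic grid. For $b\in\mathrm{BMO}$ put $\hat b(I)=(b,h_I)$ and
$$\pi_bf=\sum_I\hat b(I)\langle f\rangle_Ih_I,\qquad \Pi_b=\pi_b+\pi_b^t .$$
We have $\sum_{I\subset K}|\hat b(I)|^2\lesssim\|b\|_*^2|K|$ and $\|\pi_b\|\lesssim\|b\|_*$. Directly from the definition,
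$$\Pi_bh_I=(b-\langle b\rangle_I)h_I. \tag{3}$$

**Lemma 4.** $\pi_b$ and $\pi_b^t$ belong to $\mathcal S$.

*Proof.* Since $\mathcal S$ is closed under transposition, it suffices to treat $\pi_b$. Fix $\varepsilon>0$. The dyadic intervals that have $0$ as an endpoint or satisfy $|\hat b(I)|>\varepsilon|I|^{1/2}$ form a Carleson family. Their contribution to $\pi_b$ lies in $\mathcal S$, so we replace these coefficients by zero.

We use a stopping-time construction. The initial *tops* are the intervals $\pm[2^k,2^{k+1})$. For a top $K$, let $\mathcal D_K$ consist of the dyadic $I\subset K$ with
$$\sum_{I\subset I'\subset K}|\hat b(I')|^2/|I'|\le2\varepsilon^2 .$$
The maximal dyadic $K'\subset K$ outside $\mathcal D_K$ are new tops. They satisfy $\varepsilon^2\sum|K'|\le\sum_{\mathcal D_K}|\hat b(I)|^2$, so the tops form a Carleson family. The sets $\mathcal D_K$ partition the dyadic intervals not having $0$ as an endpoint.

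The function $g_K=\sum_{\mathcal D_K}\hat b(I)h_I$ has square function at most $\sqrt2\varepsilon1_K$. Hence $\|g_K\|_4\lesssim\varepsilon|K|^{1/4}$, and $Sf=\sum_K\langle f\rangle_Kg_K$ defines an element of $\mathcal S$.

Put $f^K=\sum_{\mathcal D_K}(f,h_I)h_I$. For $I\in\mathcal D_K$ we have $\langle f\rangle_I-\langle f\rangle_K=\langle f^K\rangle_I$. The dyadic Carleson embedding theorem gives
$$\|(\pi_b-S)f\|^2=\sum_K\sum_{I\in\mathcal D_K}|\hat b(I)|^2|\langle f^K\rangle_I|^2\le8\varepsilon^2\sum_K\|f^K\|^2\le8\varepsilon^2\|f\|^2 .\qquad∎$$

## 4. The twisted Hilbert transform: proof of A(2)

### 4.1 The derivative

Say that a bounded operator $T$ with $T^t=-T$ *has kernel* $k$ if $(T1_J,1_I)=\iint_{I\times J}k$ for all disjoint compact intervals $I,J$. The kernel determines $T$, because $(T1_I,1_I)=0$.

For real $b$ with $e^b\in A_\infty$, put $\mathsf C(b)=U_\tau HU_\tau^*$, where $\tau'=e^b$. This operator is antisymmetric and has kernel
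$$\frac{e^{b(x)/2}e^{b(y)/2}}{\pi\int_y^xe^{b}} . \tag{4}$$
For real $a$ with $\|a\circ\tau^{-1}\|_*$ small, the chain rule gives
$$\mathsf C(b+a)=U_\tau\,\mathsf C(a\circ\tau^{-1})\,U_\tau^* . \tag{5}$$

We need analytic dependence on $b$, an idea of Coifman and Meyer [CM]. Let $b$ be complex with $\|b\|_*<\varepsilon_0$, a small absolute constant. The John–Nirenberg inequality gives $|\int_Ie^b|\ge\frac12\int_I|e^b|$ for all $I$. Parametrize the curve $x\mapsto\int_0^xe^b$ by arc length and apply David's theorem. This shows that (4) is the kernel of an antisymmetric operator $\mathsf C(b)$ whose norm is at most an absolute constant.

For any $b\in\mathrm{BMO}$, the map $z\mapsto\mathsf C(zb)$ is therefore bounded on $|z|\|b\|_*<\varepsilon_0$. Its coefficients on indicators of disjoint compact intervals are holomorphic. By limits and antisymmetry, so are its coefficients on all step functions, and hence the map is holomorphic in norm. Let $L_b$ be its derivative at $0$. Cauchy's estimates give
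$$\|L_b\|\lesssim\|b\|_*,\qquad\|\mathsf C(tb)-H-tL_b\|\lesssim t^2\|b\|_*^2\quad\text{if } |t|\|b\|_*\le\varepsilon_0/2. \tag{6}$$
The operator $L_b$ is antisymmetric, with kernel
$$\frac{\frac12(b(x)+b(y))-m(x,y)}{\pi(x-y)},\qquad m(x,y)=\frac1{x-y}\int_y^xb .$$

For a compactly supported step function $f$ with jumps $j_f(y)=f(y+)-f(y-)$, we claim that
$$L_bf=\tfrac12bHf-\tfrac12H(bf)+\frac1\pi\sum_yj_f(y)\,m(\cdot,y). \tag{7}$$
By bilinearity, it suffices to take $f=1_{[p,q]}$ and pair both sides with $1_I$, where $I$ either equals $[p,q]$ or does not overlap it.

For separated intervals, the identity follows from $\partial_ym=(m-b(y))/(x-y)$. Adjacent intervals follow by continuity in $I$. For $I=[p,q]$ the left side gives zero. The first two terms on the right together give $\frac1\pi\int_p^qb(s)\log\frac{s-p}{q-s}\,ds$, and by Fubini's theorem the last term gives the negative of this. This proves (7).

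**Proposition 5.** $L_b-\frac12(\Pi_bH+H\Pi_b)\in\mathcal S$ for every $b\in\mathrm{BMO}$.

*Proof.* By Lemma 4, it suffices to prove that the bounded antisymmetric operator
$$R=L_b-\tfrac12(\Pi_bH+H\Pi_b)+\pi_{Hb}-\pi_{Hb}^t$$
lies in $\mathcal S$. We estimate its Haar matrix, in the spirit of [CJS].

Let $|I|\le|J|$. Use (3), (7), $(Hb,h_I)=-(b,Hh_I)$ and $\int Hh_I=0$. They give
$$(Rh_J,h_I)=\int\Big(b-\frac{\langle b\rangle_I+\langle b\rangle_J}2\Big)\big(h_J-\langle h_J\rangle_I\big)Hh_I+\frac1\pi\sum_yj_{h_J}(y)F(y), \tag{8}$$
where $F(y)=(m(\cdot,y),h_I)$.

Write $|J|=2^r|I|$. Let $Y_J$ consist of the endpoints and midpoint of $J$, and put $d=1+\operatorname{dist}(I,Y_J)/|I|$, a positive integer. We claim that
$$|(Rh_J,h_I)|\lesssim\|b\|_*(1+r)2^{-r/4}d^{-9/8}. \tag{9}$$

Expression (8) is invariant under affine rescaling and under adding constants to $b$. So assume $I=[0,1)$, $\langle b\rangle_I=0$ and $\|b\|_*\le1$. With $\ell=1+r+\log d$, we have $\langle|b|\rangle_J\lesssim\ell$. Also $\int_{-t}^t|b|\lesssim t\log t$ for $t\ge2$.

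Let $v(x)=\int_0^xb$. For $|y|\ge2$,
$$F(y)=\int\frac{h_I(x)v(x)}{x-y}\,dx-v(y)\int\frac{h_I(x)}{x-y}\,dx .$$
The last integral is $O(y^{-2})$, and its derivative is $O(|y|^{-3})$. Hence
$$|F(y)|\lesssim\frac{\log|y|}{|y|},\qquad|F'(y)|\lesssim\frac{|b(y)|+\log|y|}{y^2}\qquad(|y|\ge2).$$
For $|y|\le2$ we have $|F(y)|\lesssim1$, because
$$|m(x,y)|\le\|b\|_{L^2[x,y]}|x-y|^{-1/2}. \tag{10}$$

The function $h_J-\langle h_J\rangle_I$ is $O(2^{-r/2})$ and vanishes at distance less than $d-1$ from $I$. Moreover $\|Hh_I\|_2=1$, and $Hh_I(x)=O(x^{-2})$ away from $I$. Both terms in (8) are therefore $O(\ell2^{-r/2}d^{-1})$.

If $d>2^{r+1}$, then $\langle h_J\rangle_I=0$ and $|y|\approx d$ on $J$. The sum in (8) equals $-\int h_JF'$, so both terms are $O(\ell2^{r/2}d^{-2})$. In all cases, (8) is $O(\ell2^{-r/2}d^{-1}\min(1,2^r/d))$. Since $\min(1,t)\le t^{1/4}$, this gives (9).

Let $R_{r,d}$ be the part of the matrix with given $r$ and $d$. The number of its entries in each row and column is bounded by an absolute constant. By (9), the series
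$$R=\sum_{r\ge0,\,d\ge1}R_{r,d}-\sum_{r\ge1,\,d\ge1}R_{r,d}^t$$
converges absolutely in norm. It remains to show that $R_{r,d}\in\mathcal S$.

For fixed $r,d$, there are finitely many possible positions of $J$ relative to $I$. For each position, (8) and (10) show that the entry equals $|I|^{-1/2}(b,\theta_I)$ for a fixed $\theta\in L^2((1+x^2)dx)$. We have $\int\theta=0$, because (8) vanishes for constant $b$.

For every such $\theta$ and every $\varepsilon>0$, the dyadic intervals with $|(b,\theta_I)|>\varepsilon|I|^{1/2}$ form a Carleson family. If $\theta\in C_c^\infty$, this follows from the standard estimate $\sum_{I\subset K}|(b,\theta_I)|^2\lesssim_\theta\|b\|_*^2|K|$. The general case follows by approximation with such mean-zero functions, since
$$|I|^{-1/2}|(b,\theta_I)|\lesssim\|b\|_*\|\theta\|_{L^2((1+x^2)dx)} .$$

Both $h_I$ and $h_J$ are bounded multiples of $\infty$-blocks on $C_{r,d}I$. So the entries of $R_{r,d}$ of modulus greater than $\varepsilon$ define an element of $\mathcal S$. The remaining entries define an operator of norm $O(\varepsilon)$. ∎

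### 4.2 Lifting

Rotations clearly lift to $\mathcal T$. We may therefore assume that $\sigma$ fixes $1$, and pass to the line. Let $w=\sigma'\in A_\infty$. For $0\le t\le1$ set
$$\sigma_t(x)=\int_0^xw^t,\qquad U_t=U_{\sigma_t},\qquad H_t=U_tHU_t^*,\qquad b_t=(\log w)\circ\sigma_t^{-1}.$$
Then $H_0=H$ and $H_1=U_\sigma HU_\sigma^*$.

By Jensen's inequality, the weights $w^t$ have uniformly bounded $A_\infty$ constants. The reverse Hölder and John–Nirenberg inequalities then give
$$\int_I|\log w-\langle\log w\rangle_I|\,w^t\lesssim\int_Iw^t,$$
so $\sup_t\|b_t\|_*<\infty$.

By (5), $H_{t+s}=U_t\mathsf C(sb_t)U_t^*$ for small $s$. By (6), $H_t$ is Lipschitz and differentiable in norm, with derivative $U_tL_{b_t}U_t^*$. Proposition 5 and Lemmas 1 and 4 give
$$H_t'=X_tH_t+H_tX_t+Z_t,\qquad X_t=\tfrac12U_t\Pi_{b_t}U_t^*,$$
where $X_t,Z_t\in\mathcal S\subset\mathcal J$ and $\|X_t\|\le C$.

Let $q(t)$ be the class of $H_t-H$ in the Banach space $B(L^2)/\mathcal J$. For every $Y\in\mathcal J$,
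$$H_t'\equiv X_t(H_t-H-Y)+(H_t-H-Y)X_t\pmod{\mathcal J}.$$
Hence $\|q'(t)\|\le2C\|q(t)\|$. Since $q(0)=0$, Gronwall's inequality gives
$$H_t-H\in\mathcal J\qquad(0\le t\le1).$$
In particular $U_\sigma\mathcal AU_\sigma^*\subset\mathcal A$. Applying this also to $\sigma^{-1}$ gives equality.

The projections $\frac12(1+iH_t)$ form a norm-continuous path in $P+\mathcal J$. If two of them, $p$ and $p'$, satisfy $\|p-p'\|<1$, then $p'p+(1-p')(1-p)$ is an invertible element of $1+\mathcal J$. Its unitary part conjugates $p$ to $p'$. So there is a unitary $W\in1+\mathcal J$ with $WU_\sigma PU_\sigma^*W^*=P$.

Now $\operatorname{Ad}(WU_\sigma)$ is an automorphism of $\mathcal A$ that fixes $P$ and sends $M_f$ to $M_{f\circ\sigma}$ modulo $\mathcal J$. Its restriction to $P\mathcal AP=\mathcal T$ proves A(2). ∎

## 5. Proof of A(1)

For a measurable set $E$ and $\lambda\ge1$, define
$$g_{E,\lambda}=\big(1+\lambda^{-1}\log\mathcal M1_E\big)_+ .$$
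This function takes values in $[0,1]$, equals $1$ almost everywhere on $E$, and vanishes where $\mathcal M1_E\le e^{-\lambda}$. By Coifman–Rochberg, $\|g_{E,\lambda}\|_*\lesssim1/\lambda$. These facts hold on both $\mathbb R$ and $\mathbb T$. In this section we work on $\mathbb T$.

The next lemma adapts the proof of the Vitali–Hahn–Saks theorem.

**Lemma 6.** Let $p$ be a seminorm on $L^\infty$ with $p(1)=0$, for which $QC$ is separable. Suppose that $p(f)\le\liminf p(f_n)$ whenever $f_n\to f$ boundedly in measure. Then
$$\sup\{p(g):0\le g\le1,\ \|g\|_*\le\delta\}\to0\qquad(\delta\to0).$$

*Proof.* The set $\Omega=\{f\in QC:-1\le f\le1\}$ is complete for the norm $\nu(f)=\|f\|_*+\|f\|_1$. It is covered by countably many closed sets $\{f:p(f-f_j)\le\varepsilon\}$. By Baire's theorem, some neighbourhood in $\Omega$ of some $f_0\in\Omega$ has $p$-diameter at most $2\varepsilon$.

Let $g\in\Omega$ be nonnegative, and put $h=\min(g,1-f_0)$. Both $f_0+h$ and $f_0+h-g$ lie in $\Omega$. The mean oscillation of $h$ on an arc $I$ is at most twice the sum of those of $g$ and $f_0$. It is also at most $2\|g\|_1/|I|$. Since $f_0\in\mathrm{VMO}$, it follows that $\nu(h)\to0$ as $\nu(g)\to0$. Thus $p(g)\le2\varepsilon$ when $\nu(g)$ is small.

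For $g\in QC$ with $0\le g\le1$ and $\|g\|_*$ small, apply this to $(g-\langle g\rangle_{\mathbb T})_\pm$ to get $p(g)\le4\varepsilon$. For general $g$, use Fejér means and lower semicontinuity. ∎

Let $\alpha\in\operatorname{Aut}\mathcal T$ and $\beta=\hat\alpha$. Since $\mathcal K$ is the smallest nonzero closed ideal of $\mathcal T$, we have $\alpha=\operatorname{Ad}V$ for a unitary $V$ on $H^2$. Davidson's theorem gives
$$\beta(QC)=QC,\qquad\alpha(T_f)-T_{\beta f}\in\mathcal K\quad(f\in QC). \tag{11}$$
Automorphisms of $L^\infty$ are normal, so they preserve bounded convergence in measure. Also VMO is separable. Lemma 6 therefore shows that, uniformly for $0\le g\le1$,
$$\|\beta^{\pm1}g\|_*\to0\quad\text{as }\|g\|_*\to0. \tag{12}$$

**$\beta$ comes from a homeomorphism.** Let $g=g_{E,\lambda}$, and call a point $x$ *good* if $\mathcal M1_E(x)\le e^{-\lambda}$. We have $g\le2\lambda^{-1}(e^\lambda\mathcal M1_E)^{1/2}$. By Coifman–Rochberg, $g$ has average $O(1/\lambda)$ on every arc containing a good point. Hence $\|g1_K\|_*\lesssim1/\lambda$ for every arc $K$ with good endpoints. By (12), we may fix $\lambda$ so that $\|\beta^{-1}(g1_K)\|_*<\frac12$ for all such $E$ and $K$.

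Let $\eta>0$. For an arc $I$, define $E$ by $1_E=\beta1_I$. If $|I|$ is small enough, then $|E|$ is so small that, by the weak type inequality, good points divide $\mathbb T$ into finitely many arcs $K$ of length less than $\eta$.

On $I$, each $\beta^{-1}(g1_K)$ equals the indicator $\beta^{-1}1_{E\cap K}$. A nonconstant indicator on $I$ has average $\frac12$ on some subarc, by the density theorem and continuity. Its mean oscillation there is $\frac12$. So all these indicators are constant on $I$, and $E$ lies in a single $K$ up to a null set.

It follows that, for continuous $f$, the essential oscillation of $\beta^{-1}f$ on short arcs is uniformly small. Thus $\beta^{-1}$ maps $C(\mathbb T)$ into itself, and by symmetry so does $\beta$. Hence $\beta f=f\circ\sigma$ on $C(\mathbb T)$ for a homeomorphism $\sigma$.

By normality, $\sigma^{\pm1}$ preserve null sets and the formula holds on $L^\infty$. By (11), $T_\sigma$ has the same Fredholm index as $T_z$. So $\sigma$ preserves orientation.

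**The derivative is in $A_\infty$.** This part follows the idea of [J]. Let $I_1,I_2,I_3$ be consecutive short arcs of equal length, in either direction. Suppose $|\sigma I_3|\le e^{-\lambda}|\sigma I_2|$. Then $g_{\sigma I_3,\lambda}\circ\sigma$ equals $1$ on $I_3$ and $0$ on $I_1$, so its BMO norm is at least $\frac13$. For large $\lambda$ this contradicts (12). Hence $|\sigma(3I)|\le C|\sigma I|$ for short arcs $I$.

Now let $I$ be short, $E\subset I$ and $|E|\le e^{-\lambda}|I|$. The function $h=g_{E,\lambda}\circ\sigma^{-1}$ equals $1$ on $\sigma E$ and vanishes off $\sigma(3I)$. Testing its oscillation on the double of that arc gives
$$|\sigma E|\le4\|h\|_*|\sigma(3I)|\le4C\|h\|_*|\sigma I| .$$
By (12), $\|h\|_*\to0$ uniformly as $\lambda\to\infty$. This is the $A_\infty$ condition on short arcs. On the remaining arcs it follows from absolute continuity. ∎

## 6. Proof of A(3)

Inner automorphisms act trivially on the commutative quotient $L^\infty$. The proof of the converse is inspired by rigidity arguments for Roe algebras [ŠW].

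Let $\mathcal F_N$ be the set of sums of at most $N$ words $M_{f_0}PM_{f_1}\cdots PM_{f_k}$ with $k\le N$ and $\|f_j\|_\infty\le N$. The union of the $\mathcal F_N$ is dense in $\mathcal A$.

**Lemma 7.** Every sequence in $\mathcal F_N$ has a weak operator cluster point in $\mathcal A$.

*Proof.* Fix a free ultrafilter $\omega$. It suffices to show that the weak limit along $\omega$ of words of a fixed length, with uniformly bounded coefficients $f_j^n$, lies in $\mathcal A$.

Bounded sequences of operators act on the Hilbert space ultrapower of $L^2(\mathbb T)$. Let $e$ be the projection onto the constant sequences. It sends a sequence of vectors to its weak limit, so compression by $e$ gives the weak operator limit.

Let $\tilde P,\tilde Z$ be given by the constant sequences $P,M_z$. They commute with $e$. Since $[P,M_z]$ is compact, $\tilde P(1-e)$ commutes with $\tilde Z$. So does each operator $(M_{f_j^n})_n$.

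Substitute $\tilde P=e\tilde Pe+\tilde P(1-e)$ into the word, expand, and compress by $e$. The result is a finite sum of products of $P$ and operators $eBe$, where $B$ commutes with $\tilde Z$. Each $eBe$ commutes with $M_z$ and is therefore a multiplication operator. ∎

Suppose now that $\alpha=\operatorname{Ad}V$ and $\hat\alpha=\mathrm{id}$. Regard $X=VP$ as an operator on $L^2$. Then $X\mathcal AX^*\subset\mathcal A$, and we must prove that $X\in\mathcal A$.

By (11), $[X,M_f]$ is compact for $f\in QC$. Since $\mathcal K$ is separable, Lemma 6 gives, uniformly for $0\le g\le1$,
$$\|[X,M_g]\|\to0\quad\text{as }\|g\|_*\to0. \tag{13}$$
This statement transfers to the line, where we carry out the first three steps.

**Step 1. There is $C\geq 1$ such that $\int_{CI}|Xu_I|\ge C^{-1}|I|^{1/2}$ for all intervals $I$.**

Otherwise there are intervals $I_n$ for which $v_n=Xu_{I_n}$ satisfies $\int_{nI_n}|v_n|\le|I_n|^{1/2}/n$. Put
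$$B_n=\{x\in nI_n:|v_n(x)|>(n|I_n|)^{-1/2}\}.$$
Then $|B_n|\le n^{-1/2}|I_n|$ and $\int_{nI_n\setminus B_n}|v_n|^2\le n^{-3/2}$.

Take $\lambda=\frac14\log n$ and $g_n=g_{I_n,\lambda}(1-g_{B_n,\lambda})$, so that $\|g_n\|_*\to0$. For large $n$, $g_n$ vanishes almost everywhere off $nI_n\setminus B_n$. It equals $1$ on $I_n$ except on a set of measure $O(n^{-1/4}|I_n|)$. By (13),
$$\|v_n\|\le\|(1-g_n)u_{I_n}\|+\|[X,M_{g_n}]\|+\|g_nv_n\|\to0 .$$
But $\|v_n\|=\|Pu_{I_n}\|=2^{-1/2}$, a contradiction.

**Step 2. If the intervals $I_n$ are disjoint, then $X\sum u_{I_n}\otimes u_{I_n}\in\mathcal A$.**

We use linking in $\mathcal A$. Proposition 3 and $X\mathcal AX^*\subset\mathcal A$ give $(Xu_{I_n})\sim(Xu_{I_n})$. By Step 1, there are $\infty$-blocks $a_n$ on $CI_n$ with $|\langle a_n,Xu_{I_n}\rangle|\ge C^{-3/2}$. Proposition 3 also gives $(a_n)\sim(u_{I_n})$. By Lemma 2, $(Xu_{I_n})\sim(u_{I_n})$, which proves the claim.

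**Step 3. For every $\varepsilon>0$ there is $r>0$ with $\operatorname{dist}(XM_{1_{(-r,r)}},\mathcal A)\le\varepsilon$.**

Suppose not. For $r$ a power of $2$ and $2^{-k}<r$, let $G(k,r)=\sum u_I\otimes u_I$, summed over the dyadic intervals of length $2^{-k}$ in $\{2^{-k}\le|x|\le r\}$. As $k\to\infty$, $G(k,r)\to M_{1_{(-r,r)}}$ strongly. By Lemma 7, for each $r$ and $N$ there must be a $k$ with
$$\operatorname{dist}(XG(k,r),\mathcal F_N)\ge\varepsilon .$$

Start with $r_1=1$. Choose such a $k_N$ for $(r_N,N)$, and set $r_{N+1}=2^{-k_N}$. Let $G=\sum_NG(k_N,r_N)$. By Step 2, $XG\in\mathcal A$, so $\operatorname{dist}(XG,\mathcal F_N)<\varepsilon$ for some $N$.

Multiply on the right by the indicator of $\{r_{N+1}\le|x|\le r_N\}$. This maps $\mathcal F_N$ into itself and turns $G$ into $G(k_N,r_N)$, contradicting the choice of $k_N$.

**Step 4. Conclusion.**

The hypotheses on $X$ are invariant under rotations, so Step 3 applies at every point of $\mathbb T$. By compactness, there are finitely many open arcs $O_j$ covering $\mathbb T$, and operators $Y_j\in\mathcal A$, with $\|XM_{1_{O_j}}-Y_j\|\le2\varepsilon$.

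Choose real continuous $\chi_j$ supported in $O_j$ with $\sum\chi_j^2=1$. Then $X-\sum M_{\chi_j}XM_{\chi_j}$ is compact, and
$$\Big\|\sum_jM_{\chi_j}(X-Y_j)M_{\chi_j}\Big\|\le2\varepsilon .$$
Hence $X\in\mathcal A$ and $V\in P\mathcal AP=\mathcal T$. Theorem A is proved. ∎

## 7. Proof of Theorem B

### Sufficiency

Suppose $\sigma$ preserves orientation and $\log|\sigma'|\in\mathrm{VMO}$. Then $\sigma\in\mathrm{SQS}$. We first show that $D=U_\sigma PU_\sigma^*-P$ is compact on $L^2(\mathbb T)$.

The operator $D$ commutes with $C(\mathbb T)$ modulo $\mathcal K$. So it suffices to treat $M_\chi DM_\chi$ for continuous $\chi$ supported in a proper closed arc. After composing with rotations, we may assume $\sigma(1)=1\notin\operatorname{supp}\chi$.

Put $s=c^{-1}\sigma c$. The Cayley unitary carries $U_\sigma$ to $M_uU_s$, where $u(x)$ is the phase of $(s(x)+i)/(x+i)$. This function is continuous on $\mathbb R\cup\{\infty\}$, so $[P,M_u]$ is compact. It therefore suffices to prove that $M_{1_I}(\mathsf C(\log s')-H)M_{1_I}$ is compact for each compact interval $I$.

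By (4), this operator depends only on $\log s'|_I$, which has vanishing mean oscillation. Extend that restriction by even reflection and periodicity to a function $b$. Then $b$ is a BMO limit of smooth periodic real functions $b_n$, and in particular $e^b\in A_\infty$. By (5), (6) and Jones's theorem, $\mathsf C(b_n)\to\mathsf C(b)$ in norm. Each $M_{1_I}(\mathsf C(b_n)-H)M_{1_I}$ is antisymmetric with a bounded kernel, hence Hilbert–Schmidt. So $D$ is compact.

It follows that $PM_{z^k}U_\sigma|_{H^2}$ is essentially unitary for every integer $k$. For a suitable $k$ it has index zero, and is then a compact perturbation of a unitary $V$. We obtain $VT_fV^*-T_{f\circ\sigma}\in\mathcal K$ for all $f$. Since $\mathcal K\subset\mathcal T$, $\operatorname{Ad}V$ is the required automorphism.

### Necessity

Assume (1). By Theorem A, $\sigma\in\mathrm{SQS}$. For $f\in H^\infty$, apply $\alpha$ to $T_{|f|^2}=T_{\bar f}T_f$. This shows that $(1-P)M_{f\circ\sigma}P$ is compact, so
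$$f\circ\sigma\in H^\infty+C\qquad(f\in H^\infty). \tag{14}$$
We show that (14) forces $\log|\sigma'|\in\mathrm{VMO}$. A related characterization, through compactness of an operator on BMOA, appears in [LS].

Suppose the conclusion fails. After rotations and passage to the line, there are intervals $[x_n,x_n+r_n]$, tending to a finite point $x_\infty$, on which the mean oscillation of $\log\sigma'$ is bounded below. Put $y_n=\sigma(x_n)$, $y_\infty=\sigma(x_\infty)$, $\rho_n=\sigma(x_n+r_n)-y_n$, and
$$\sigma_n(x)=\frac{\sigma(x_n+r_nx)-y_n}{\rho_n},\qquad\tau_n=\sigma_n^{-1}.$$
These maps fix $0$ and $1$, and their derivatives have uniformly bounded $A_\infty$ constants. The derivatives are therefore locally uniformly integrable. Along a subsequence, $\tau_n\to\tau$ and $\sigma_n\to\tau^{-1}$ locally uniformly, with both limits locally absolutely continuous.

For continuous $\phi\in H^1(\mathbb R)$, put $\phi_n=(\phi\circ\tau_n)\tau_n'$. This sequence is uniformly integrable and has uniformly small tails. It converges weakly in $L^1$ to $(\phi\circ\tau)\tau'$. We claim that
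$$\operatorname{dist}_{L^1}(\phi_n,H^1)\to0. \tag{15}$$

Otherwise, by duality, along a subsequence there are $f_n$ in the unit ball of $H^\infty$ with $|\int f_n\phi_n|\ge\kappa>0$. Consider
$$e_n(y)=\frac{i\sqrt{\rho_n}}{y-y_n+i\sqrt{\rho_n}}\cdot\frac{y-y_\infty}{y-y_\infty+i\rho_n^2}.$$
These continuous functions lie in the unit ball of $H^\infty$ and vanish at $y_\infty$. They tend to zero uniformly off each neighbourhood of $y_\infty$. Also $e_n(y_n+\rho_ny)\to1$ locally in measure.

Fix $0<\eta<\kappa/\|\phi\|_1$. Passing to a subsequence and relabelling, we may make the sets $\{|e_n|>\eta2^{-n}\}$ disjoint. Then $\sum|e_n|\le1+\eta$, so
$$F(y)=\sum_ne_n(y)\,f_n\big((y-y_n)/\rho_n\big)$$
belongs to $H^\infty$. Moreover,
$$|F(y_n+\rho_ny)-f_n(y)|\le\eta+2|1-e_n(y_n+\rho_ny)| .$$
Therefore $\liminf|\int F(y_n+\rho_ny)\phi_n(y)\,dy|\ge\kappa-\eta\|\phi\|_1>0$. But this integral equals $\int(F\circ\sigma)(x_n+r_nx)\phi(x)\,dx$. That tends to zero by (14), since $\phi$ annihilates $H^\infty$, including the constants. This proves (15).

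By (15), $(\phi\circ\tau)\tau'\in H^1$ for all continuous $\phi\in H^1$. By duality, composition with $\tau^{-1}$ maps $H^\infty$ into itself. The corresponding circle homeomorphism thus lies in the disc algebra, so it is a Möbius map. Since $\tau$ fixes $0$, $1$ and $\infty$, it is the identity.

Now take $\phi=(x+i)^{-2}$ and put
$$p_n(y)=\frac{|\phi_n(y)|}{|\phi(y)|}=\tau_n'(y)\frac{1+y^2}{1+\tau_n(y)^2}.$$
The phases of $\phi_n$ converge locally uniformly to that of $\phi$, so $\|\phi_n-\phi p_n\|_1\to0$. Viewed on the circle, the $p_n$ are real and have mean one. By (15), there are $q_n\in H^1(\mathbb T)$ with $\|p_n-q_n\|_1\to0$. Then $\|\operatorname{Im}q_n\|_1\to0$, and Kolmogorov's weak type inequality gives $q_n\to1$ in measure.

Hence $\tau_n'\to1$ in measure on $[0,1]$, and in $L^1[0,1]$ by uniform integrability. So
$$\int_0^1|\sigma_n'-1|=\int_0^1|1-\tau_n'|\to0 .$$
The functions $\log\sigma_n'$ are thus bounded in BMO and tend to zero in measure on $[0,1]$. By the John–Nirenberg inequality, their mean oscillations on $[0,1]$ tend to zero. This contradicts the choice of the intervals. ∎

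## References

[BS] C. Bellavita, G. Stylogiannis, *A discrete Mellin calculus in the Toeplitz algebra*, arXiv:2609.09453.

[CF] R. Coifman, C. Fefferman, *Weighted norm inequalities for maximal functions and singular integrals*, Studia Math. 51 (1974).

[CJS] R. Coifman, P. Jones, S. Semmes, *Two elementary proofs of the $L^2$ boundedness of Cauchy integrals on Lipschitz curves*, J. Amer. Math. Soc. 2 (1989).

[CM] R. Coifman, Y. Meyer, *Lavrentiev's curves and conformal mappings*, Institut Mittag-Leffler report, 1983.

[CR] R. Coifman, R. Rochberg, *Another characterization of BMO*, Proc. Amer. Math. Soc. 79 (1980).

[Da] G. David, *Opérateurs intégraux singuliers sur certaines courbes du plan complexe*, Ann. Sci. École Norm. Sup. 17 (1984).

[Do] R. G. Douglas, *Banach Algebra Techniques in Operator Theory*, Academic Press, 1972.

[Dv] K. Davidson, *On operators commuting with Toeplitz operators modulo the compact operators*, J. Funct. Anal. 24 (1977), 291–302.

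[FGW] X. Fang, K. Guo, Z. Wang, *Composition operators with quasiconformal symbols*, arXiv preprint, April 2018.

[G] J. Garnett, *Bounded Analytic Functions*, Academic Press, 1981.

[J] P. Jones, *Homeomorphisms of the line which preserve BMO*, Ark. Mat. 21 (1983).

[LS] T. Liu, Y. Shen, *A compactness characterization of strongly symmetric homeomorphisms*, arXiv:2608.28074.

[MSS] A. Marcus, D. Spielman, N. Srivastava, *Interlacing families II: Mixed characteristic polynomials and the Kadison–Singer problem*, Ann. of Math. 182 (2015).

[MX1] P. Muhly, J. Xia, *Automorphisms of the Toeplitz algebra*, Proc. Amer. Math. Soc. 116 (1992), 1067–1076.

[MX2] P. Muhly, J. Xia, *Calderón–Zygmund operators, local mean oscillation and certain automorphisms of the Toeplitz algebra*, Amer. J. Math. 117 (1995), 1157–1201.

[MX3] P. Muhly, J. Xia, *On automorphisms of the Toeplitz algebra*, Amer. J. Math. 122 (2000), 1121–1138.

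[Sa] Y. Sang, *The Cesàro operator, Rhaly operators, and the Toeplitz algebra*, arXiv:2608.25740.

[ŠW] J. Špakula, R. Willett, *On rigidity of Roe algebras*, Adv. Math. 249 (2013).
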